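\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{con}[thm]{Conjecture}

\begin{document}

\title[Positivity of simplicial volume]{Positivity of simplicial volume for
closed nonpositively curved four-manifolds: the real analytic case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kim and Wan state that $\|M\|\ge\frac1{11}|\chi(M)|$ for every closed
nonpositively curved $4$-manifold. We do not prove this inequality in general.
We show that one step of their proof fails for geodesic simplices whose
Jacobian changes sign, and we have not been able to repair it. What we prove,
by a short and different argument, is that a closed nonpositively curved
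manifold of dimension at least three has positive simplicial volume if one
point of its universal cover is not the apex of a flat sector. For real
analytic $4$-manifolds, this gives the implication
$\chi(M)\ne0\Rightarrow\|M\|>0$ and Gromov's conjecture on negative Ricci
curvature. The inequality itself is verified, with better constants, in higher
rank and for cycles of immersed simplices.
\end{abstract}

\maketitle

\section{Introduction}

For a closed, connected, oriented $n$-manifold $M$, Gromov \cite{Gr82} defined
the simplicial volume
\[
\|M\|=\inf\Big\{\sum_i|a_i| : \sum_i a_i\sigma_i
\text{ is a real singular cycle representing }[M]\Big\}.
\]
For nonorientable $M$, one takes half the value on the orientation cover.

This invariant is positive in negative curvature \cite{Gr82,IY} and for locally
symmetric spaces of noncompact type \cite{LS,BK}. In nonpositive curvature,
Connell and Wang \cite[Corollary 1.5]{CW} proved positivity when there is a
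point from which no geodesic ray carries a nonzero perpendicular parallel
Jacobi field. The first conjecture below is due to Gromov \cite{Gr82}, and the
second to Connell, Ruan and Wang \cite[Conjecture 4]{CRW23}.

\begin{con}\label{con1}
A closed manifold with nonpositive sectional curvature and negative Ricci
curvature has positive simplicial volume.
\end{con}

\begin{con}\label{con2}
For a closed nonpositively curved $4$-manifold, $\|M\|$ vanishes exactly when
$\chi(M)$ does.
\end{con}

For real analytic $4$-manifolds, $\chi(M)=0$ implies $\|M\|=0$
\cite[Corollary 1]{CRW23}, and positivity is known in rank one when certain
totally geodesic hypersurfaces are present \cite[Corollary 1.3]{CRW24}. Kim and
Wan \cite[Theorem 1.4]{KW} state the inequality
\begin{equation}\label{KW}
\|M\|\ge\tfrac1{11}|\chi(M)|
\end{equation}
for all closed nonpositively curved $4$-manifolds. From it they deduce
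Conjecture \ref{con1} in dimension four and Conjecture \ref{con2} for analytic
metrics.

\emph{The present paper falls short of \eqref{KW}.} The argument of \cite{KW}
applies the Allendoerfer--Weil formula \cite{AW} to perturbed geodesic
simplices, and it needs the Jacobian of each simplex to keep one sign. In
Section \ref{sec-fold} we show that this already fails in
$\mathbb H^2\times\mathbb H^2$. We know no counterexample to \eqref{KW}, but we
also know no complete proof of it.

Our main theorem recovers the applications of \eqref{KW} to analytic metrics,
without straightening any simplex. Let $X$ be the universal cover of $M$. A
\emph{flat sector with apex $o\in X$} is the image of a cone
$\{av+bw:a,b\ge0\}\subset T_oX$, with $v,w$ linearly independent, on which
$\exp_o$ preserves distances.

\begin{thm}\label{main}
Let $M$ be a closed nonpositively curved manifold of dimension $n\ge3$. If some
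point of $X$ is not the apex of a flat sector, then $\|M\|>0$.
\end{thm}

A flat sector carries a perpendicular parallel Jacobi field along each boundary
ray. So Theorem \ref{main} contains the result of Connell and Wang quoted above
for $n\ge3$. Together with Schroeder's description of flats \cite{Sch}, it has
the following consequence.

\begin{cor}\label{cor}
Let $M$ be a closed real analytic nonpositively curved $4$-manifold. If $M$ has
rank one, or $\chi(M)\ne0$, or the Ricci curvature is negative, then
$\|M\|>0$. Hence Conjectures \ref{con1} and \ref{con2} hold for real analytic
$4$-manifolds.
\end{cor}

We obtain the inequality \eqref{KW} itself in two situations.

\begin{prop}\label{prop}
Let $M$ be a closed oriented smooth $4$-manifold.
\begin{itemize}
\item[(i)] If $M$ is nonpositively curved of rank at least two, then
$\|M\|\ge4|\chi(M)|$.
\item[(ii)] If $\sum a_i\sigma_i$ is a fundamental cycle in which every
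$\sigma_i$ is a smooth immersion, then $\sum|a_i|\ge\frac23|\chi(M)|$.
\end{itemize}
\end{prop}

Neither part is new. Part (i) is the standard cup product estimate. Part (ii)
is due to Bucher; see Bucher, Francaviglia and Rago \cite[Theorem 1.5]{BFR},
where the same cones and the same constant appear. We include a short proof,
which shows that immersed simplices need neither a curvature hypothesis nor
the Allendoerfer--Weil formula.

Two things are left unproved. One is a universal constant in rank one, even for
analytic metrics. The other is the implication $\chi(M)\ne0\Rightarrow\|M\|>0$
for smooth metrics of rank one in which every point is the apex of a flat
sector.

The proof of Theorem \ref{main} borrows several ideas. Working near one good
point is the strategy of \cite{CW}. Convex combinations of visual directions
come from the barycenter method \cite{BCG,LS}. Our local cocycle is a smoothed
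form of the one behind Sullivan's bound for flat bundles \cite{Su}, and
Lemma \ref{lem2} is a variant of \cite[Lemma III.3.1]{Ba95}. The additional step
is to sum the local cocycle over a single orbit and to bound the sum by
counting. This replaces the usual Jacobian estimate.

\section{Positivity of simplicial volume}

We first fix notation and prove three lemmas about angles. We then prove
Theorem \ref{main} and specialize to dimension four. The last subsection
explains the problem with the proof of \eqref{KW}.

\subsection{Definitions and notation}

Passing to a double cover, we assume that $M$ is oriented. Let $\Gamma$ be the
deck group of $X$.

\subsubsection{Cocycles}
A $\Gamma$-invariant function $c\colon X^{n+1}\to\mathbb R$ defines a singular
cochain on $M$, by evaluation on the vertices of a lifted simplex. If $c$ is a
bounded cocycle, then
\begin{equation}\label{dual}
|\langle c,[M]\rangle|\le\|c\|_\infty\,\|M\|.
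\end{equation}

\subsubsection{Directions and slopes}
Let $u_x(p)\in T_xX$ be the unit vector pointing from $x$ to $p$, and put
$u_x(x)=0$. Away from the diagonal, $u_x(p)$ is continuous in
$(x,p)\in X\times(X\cup\partial X)$. For distinct points $p,x,y$, set
\[
g(p;x,y)=\cos\angle_x(p,y)+\cos\angle_y(p,x).
\]
This is the total increase in the slope of the convex function $d(p,\cdot)$
along the segment $[x,y]$. In particular, $g\ge0$.

We use the following form of the flat sector theorem
\cite[II.9.8(2) and II.9.9]{BH}. Let $\xi,\zeta\in\partial X$, and let $\gamma$
be the ray from $o$ to $\zeta$. If $\angle_{\gamma(s)}(\xi,\zeta)$ is
independent of $s$ and lies in $(0,\pi)$, then the rays from $o$ to $\xi$ and
$\zeta$ bound a flat sector.

\subsection{Angles at the points of an orbit}

Fix a point $o$ that is not the apex of a flat sector, and let $S=\Gamma o$.
Since the action is proper, the number of points of $S$ in a ball is bounded in
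terms of the radius. The hypothesis on $o$ enters only through the next lemma.

\begin{lem}\label{lem1}
Let $x_k\in S$, and let $p_k\ne y_k$ be points whose distances from $x_k$ tend
to infinity. If $g(p_k;x_k,y_k)\to0$, then $\sin\angle_{x_k}(p_k,y_k)\to0$.
\end{lem}

\begin{proof}
Translating by $\Gamma$, we take $x_k=o$. If the conclusion fails, then along a
subsequence $p_k\to\xi$ and $y_k\to\zeta$ in $\partial X$, with
$0<\angle_o(\xi,\zeta)<\pi$. The unit speed geodesics $\gamma_k$ from $o$ to
$y_k$ converge to the ray $\gamma$ from $o$ to $\zeta$. For fixed $s$ and large
$k$, convexity gives
\[
0\le\cos\angle_o(p_k,y_k)-\cos\angle_{\gamma_k(s)}(p_k,y_k)\le g(p_k;o,y_k).
\]
In the limit, $\angle_{\gamma(s)}(\xi,\zeta)=\angle_o(\xi,\zeta)$ for all $s$.
So $o$ is the apex of a flat sector, a contradiction.
\end{proof}

\begin{lem}\label{lem2}
There are $\alpha\in(0,\pi/4)$ and $D>0$ such that $d(x,[p,q])\le D$ whenever
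$x\in S$ and $\angle_x(p,q)\ge\pi-2\alpha$.
\end{lem}

\begin{proof}
Otherwise there is a sequence of triples $(x,p,q)$ with $\angle_x(p,q)\to\pi$
and $d(x,y)\to\infty$, where $y$ is the point of $[p,q]$ nearest to $x$. The
triangle $xpq$ has acute angles at $p$ and $q$. Hence $y$ is interior to
$[p,q]$, and $\angle_y(p,x)=\angle_y(q,x)=\pi/2$. The angles $\angle_x(p,y)$ and
$\angle_x(q,y)$ are then at most $\pi/2$, and their sum is at least
$\angle_x(p,q)$. So both tend to $\pi/2$. Thus
$g(p;x,y)=\cos\angle_x(p,y)\to0$, which contradicts Lemma \ref{lem1}.
\end{proof}

Given $p_0,\dots,p_n\in X$, let $P_x\subset T_xX$ be the affine simplex with
ordered vertices $u_x(p_0),\dots,u_x(p_n)$. Let $G_x$ be the Gram matrix of
these vectors. Call $x$ \emph{thin} if there is a unit vector $w\in T_xX$ such
that every $u_x(p_i)$ is within angle $\alpha$ of $w$ or of $-w$.

\begin{lem}\label{lem3}
There are $\eta\in(0,1/2)$ and $R>0$, independent of $p_0,\dots,p_n$, with the
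following property. Let $x,y\in S$ be at distance at least $R$ from each other
and from every $p_i$. If $P_x$ meets the closed $\eta$-ball about $0$, and the
entries of $G_x-G_y$ have absolute value at most $\eta$, then $x$ is thin.
\end{lem}

\begin{proof}
Take a sequence of counterexamples with $\eta\to0$ and $R\to\infty$. Along a
subsequence, $G_x$ and $G_y$ have a common limit $G$, and the limits
\[
a_i=\lim\langle u_x(p_i),u_x(y)\rangle,\qquad
b_i=\lim\langle u_y(p_i),u_y(x)\rangle
\]
exist. We have $a_i+b_i=\lim g(p_i;x,y)\ge0$. By Lemma \ref{lem1},
\begin{equation}\label{zero}
a_i+b_i=0\quad\Longrightarrow\quad a_i=\pm1 .
\end{equation}

The condition on $P_x$ gives weights $t_i\ge0$ of sum one with
$\sum_{i,j}t_it_jG_{ij}=0$. So both $\sum t_iu_x(p_i)$ and $\sum t_iu_y(p_i)$
tend to zero, and $\sum t_i(a_i+b_i)=0$. Hence $a_i+b_i=0$ for some $i$. For
this $i$, \eqref{zero} gives $a_i=s$ and $b_i=-s$ with $s=\pm1$. This means that
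\[
|u_x(y)-s\,u_x(p_i)|\to0,\qquad |u_y(x)+s\,u_y(p_i)|\to0 .
\]
Therefore $a_j=sG_{ij}$ and $b_j=-sG_{ij}$ for every $j$. By \eqref{zero} again,
every $a_j$ is $\pm1$. So $x$ is eventually thin, with $w=u_x(y)$, a
contradiction.
\end{proof}

\subsection{Proof of main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\alpha,D,\eta,R$ as above. For $x\in S$, let $\omega_x$ be a smooth
nonnegative $n$-form on $T_xX$ of integral one, supported in the $\eta$-ball
and chosen $\Gamma$-equivariantly. Define
\[
c_x(p_0,\dots,p_n)=\int_{P_x}\omega_x,\qquad c=\sum_{x\in S}c_x .
\]
Each $c_x$ is a cocycle by Stokes' theorem. It satisfies $|c_x|\le1$ and
$|c_x|\le C\operatorname{vol}(P_x)$. Here and below, constants $C$ do not depend
on $p_0,\dots,p_n$. For a fixed tuple, $P_x$ shrinks to a unit vector as
$x\to\infty$, so the sum is finite. Thus $c$ is a $\Gamma$-invariant cocycle. By
\eqref{dual}, it is enough to show that $\langle c,[M]\rangle=1$ and that $c$ is
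bounded.

\smallskip
\emph{Step 1: the value on $[M]$.}
Triangulate $M$ and lift the triangulation to $X$. Let $F\colon X\to T_oX$ be
affine on each simplex and equal to $u_o$ at the vertices. Unfolding the sum
over $\Gamma$ gives $\langle c,[M]\rangle=\int_XF^*\omega_o$. The simplices have
bounded diameter, so $|F(p)-u_o(p)|\to0$ as $p\to\infty$. The map $u_o$ has
degree one from any large sphere about $o$ to the unit sphere. Hence $F$ has
degree one over the $\eta$-ball, and $\langle c,[M]\rangle=1$.

\smallskip
\emph{Step 2: points that are not thin.}
Fix $p_0,\dots,p_n$. Only boundedly many $x\in S$ lie within $R$ of some $p_i$,
and we discard them. Call a remaining point \emph{active} if $c_x\ne0$. Then
$P_x$ meets the $\eta$-ball.

Cover the matrices with entries in $[-1,1]$ by finitely many cubes of side
$\eta$. By Lemma \ref{lem3}, two active points that are not thin, and whose Gram
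matrices lie in the same cube, are less than $R$ apart. So the number of active
points that are not thin is bounded, and they contribute at most $C$.

\smallskip
\emph{Step 3: thin points.}
At a thin active point, the indices split into the set $I$ of directions near
$w$ and the set $J$ of directions near $-w$. Both sets are nonempty, because
$\cos\alpha>\eta$. There are fewer than $2^{n+1}$ possible pairs $(I,J)$. Fix
one, and let $T$ be the finite set of thin active points at which it occurs. We
may assume that $T\ne\emptyset$. By Lemma \ref{lem2}, $T$ lies within $D$ of
$[p_i,p_j]$ for all $i\in I$ and $j\in J$.

We need an elementary estimate. If $x\ne y,q$, both $x$ and $y$ lie within $D$
of $[p,q]$, and $d(p,x)\le d(p,y)$, then
\begin{equation}\label{angle}
\angle_x(y,q)\le\frac{4\pi D}{d(x,y)} .
\end{equation}
To see this, we may assume that $d(x,y)>4D$. The nearest points
$\bar x,\bar y\in[p,q]$ satisfy $d(\bar x,\bar y)>2D$ and
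$d(p,\bar y)\ge d(p,\bar x)-2D$. Hence $\bar y\in[\bar x,q]$. By convexity,
$\bar y$ is within $D$ of $[x,q]$, so $y$ is within $2D$ of $[x,q]$. Comparison
with the Euclidean plane gives $\angle_x(y,q)\le\arcsin(2D/d(x,y))$, and
\eqref{angle} follows.

Choose $i_0\in I$ and $j_0\in J$. Let $y$ be a point of $T$ farthest from
$p_{i_0}$, and $y'$ a point of $T$ farthest from $p_{j_0}$. Put
$r(x)=\min\{d(x,y),d(x,y')\}$. For $x\in T\setminus\{y,y'\}$, apply
\eqref{angle} to $y$ and the segments $[p_{i_0},p_j]$, $j\in J$. Apply it also
to $y'$ and the segments $[p_{j_0},p_i]$, $i\in I$. It follows that each of the
sets $\{u_x(p_i)\}_{i\in I}$ and $\{u_x(p_j)\}_{j\in J}$ has diameter at most
$8\pi D/r(x)$.

Thus $P_x$ has a spanning tree with $n-1$ edges of length at most $8\pi D/r(x)$
and one edge of length at most $2$. Hadamard's determinant inequality gives
\[
|c_x|\le C\operatorname{vol}(P_x)\le C\,r(x)^{1-n}.
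\]
Since $T$ lies within $D$ of a single geodesic, for each integer $m\ge0$ the
points of $T$ with $m\le r(x)<m+1$ lie in four balls of radius $3D+1$. Their
number is therefore bounded independently of $m$. Using $|c_x|\le1$ for $m=0$,
we obtain
\[
\sum_{x\in T}|c_x|\le C\Big(1+\sum_{m\ge1}m^{1-n}\Big).
\]
The series converges because $n\ge3$. Hence $c$ is bounded.
\end{proof}

\subsection{Four-manifolds}

The rank of $M$ is the least dimension of the space of parallel Jacobi fields
along a geodesic. We quote two results about closed nonpositively curved
manifolds.
\begin{itemize}
\item \emph{Rank rigidity} \cite{Ba85,BS}. If $M$ has rank at least two, then
$X$ is a nontrivial Riemannian product or a symmetric space of noncompact type
and rank at least two.
\item \emph{Schroeder's theorem} \cite{Sch}; see also
\cite[Theorem 2.5]{Xie}. If $M$ is real analytic, of dimension four and of rank
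one, then $X$ has finitely many $\Gamma$-orbits of maximal higher rank
submanifolds, each of dimension two or three. In particular, all complete
$2$-flats lie in a countable union of submanifolds of dimension at most three.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{prop}]
(i) Irreducible symmetric spaces of higher rank have dimension at least five,
so $X$ is a product. If $X$ splits off a line, the Euler form vanishes and
$\chi(M)=0$.

Otherwise $X=X_1\times X_2$, with nonflat surfaces $X_k$. After passing to a
finite cover, $\Gamma$ preserves the factors and their orientations. The Euler
form is then $(4\pi^2)^{-1}\,K_1dA_1\wedge K_2dA_2$. The class of $K_kdA_k$ is
represented by the cocycle that assigns to three points the total curvature of
the oriented geodesic triangle spanned by their projections to $X_k$. This
cocycle is bounded by $\pi$. Applying \eqref{dual} to the cup product gives
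$4\pi^2|\chi(M)|\le\pi^2\|M\|$.

(ii) In barycentric coordinates on $\Delta^4$, let
$Y=\sum_{j<k}t_jt_k(e_k-e_j)$. This vector field vanishes only at the vertices,
and it restricts on each face to the field given by the same formula. So for
every $\lambda>0$, the simplices $\lambda\,d\sigma_i(Y)$ with coefficients $a_i$
form a cycle in $TM$ that is homologous to the zero section. Let $U$ be a Thom
form whose restriction to each fiber is a nonnegative radial bump form. Then
\[
\chi(M)=\sum_ia_i\int_{\Delta^4}\big(\lambda\,d\sigma_i(Y)\big)^*U .
\]

Let $\lambda\to\infty$. As $\sigma_i$ is an immersion, the integrand is supported
within distance $O(1/\lambda)$ of the vertices. The linear part of $Y$ at $e_k$
is $\sum_{j\ne k}\operatorname{sgn}(j-k)\,t_j(e_j-e_k)$. Rescaling by $\lambda$ at
each vertex shows that the $i$-th integral tends to
$\pm\sum_{k=0}^4(-1)^k\theta_k$. Here $\theta_k$ is the fraction of the unit
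sphere covered by the cone on the four vectors
$\operatorname{sgn}(j-k)\,d\sigma_i(e_j-e_k)$ at $\sigma_i(e_k)$. Each such cone
lies in a half-space, so $0\le\theta_k\le\frac12$. The limit therefore has
absolute value at most $\frac32$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Suppose that $M$ has rank one. By Schroeder's theorem, some point $o$ lies on no
complete $2$-flat. If $o$ were the apex of a flat sector, tangent to a plane
$\Pi\subset T_oX$, then the analytic function
$d(\exp_ov,\exp_ow)^2-|v-w|^2$ would vanish on an open subset of $\Pi\times\Pi$.
It would then vanish identically, and $\exp_o\Pi$ would be a flat through $o$.
So Theorem \ref{main} applies.

Suppose that $M$ has higher rank. If $\chi(M)\ne0$, apply
Proposition \ref{prop}(i). If the Ricci curvature is negative, then $X$ is a
product of two negatively curved surfaces, so $\chi(M)>0$ and the same
proposition applies. The remaining implication in Conjecture \ref{con2} is
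\cite[Corollary 1]{CRW23}.
\end{proof}

\subsection{Gauss--Bonnet for folded geodesic simplices}\label{sec-fold}

Let $\sigma\colon\Delta^4\to X$ be a geodesic simplex, obtained by coning
successively to $p_1,\dots,p_4$ from $p_0$. Write $\sigma^*dv=J\,dt$. In the proof
of \cite[Theorem 1.4]{KW}, $\sigma$ is replaced by the embedding
$\sigma^\varepsilon(t)=(\sigma(t),\varepsilon t)$ into $X\times\mathbb R^4$. Its
image is given a Riemannian volume form whose pullback is required to converge
to $J\,dt$. This convergence is used to write $\chi(M)$ as a limit of intrinsic
Gauss--Bonnet integrals.

The simplex is connected, so the pullback is
\[
\pm\sqrt{\det(d\sigma^{T}d\sigma+\varepsilon^2I)}\;dt
\]
with one sign throughout. Its only possible limits are $\pm|J|\,dt$. The required
volume forms therefore do not exist when $J$ changes sign.

This does occur. Take $X=\mathbb H^2\times\mathbb H^2$. In the first factor, erect
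perpendiculars $[q_0,q_2]$ and $[q_1,q_3]$ of length $a$ on the same side of a
segment $[q_0,q_1]$ of length $L$. In the second factor, take a unit speed line
$\ell$ and a point $m\notin\ell$. Put
\begin{gather*}
p_0=(q_0,\ell(0)),\qquad p_1=(q_1,\ell(0)),\\
p_2=(q_2,\ell(1)),\qquad p_3=(q_3,\ell(1)),\qquad p_4=(q_0,m).
\end{gather*}
The map $\sigma$ is smooth near $e_0$ and $e_1$. For $k=0,1$, its differential
at $e_k$ sends $e_j-e_k$ to $\exp_{p_k}^{-1}p_j$.

Use the parallel frame along $[p_0,p_1]$ formed by the direction of this edge,
its normal in the first factor toward $q_2$, the vector $\ell'(0)$, and the
normal to $\ell$ toward $m$. In this frame,
\[
J(e_k)=L\,h\,(\nu_2-\nu_3).
\]
Here $h>0$ is the fourth component of $\exp_{p_k}^{-1}p_4$, and $\nu_j$ is the
second component of $\exp_{p_k}^{-1}p_j$. Let $b=d(q_0,q_3)$, so that $b>a$. At
$p_0$, the hyperbolic sine law gives
\[
\nu_2=a,\qquad \nu_3=\frac{b\sinh a}{\sinh b}<a .
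\]
At $p_1$, the two values are exchanged. Thus $J(e_0)>0>J(e_1)$.

The sign change survives small perturbations of the vertices, and the example
can be made arbitrarily small. This agrees with the remark in \cite{BFR} that,
outside constant curvature, straightenings with geodesic edges are not immersed
in dimension three or more.

Cutting $\Delta^4$ along $\{J=0\}$ would restore the signs, but it creates new
boundary terms that are not estimated in \cite{KW}. To complete that proof, one
would have to bound these terms, or else show that $\|M\|$ can be computed with
simplices that do not fold. We have done neither.

\end{document}
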